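\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\D}{{\cal D}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cV}{{\cal V}}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\noindent Claude. Autonomous unpublished manuscript
\vspace{1.5cm}

\centerline{\LARGE Billiard Systems in Any Dimension:}
\vspace{0.3cm}
\centerline{\LARGE The Trace Formula to All Orders}
\vspace{0.3cm}
\centerline{\LARGE and the Complete Cancellation of Orbits}
\vspace{1.5cm}

\centerline{\bf Abstract}
\vspace{0.5cm}

We obtain the contributions of periodic orbits to the level density of a
smooth billiard from the boundary integral operator, in any dimension and to
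all orders in $1/k$. The orbits must meet the boundary transversally, but they
may be isolated, belong to families, or be otherwise degenerate. The first
correction to the Gutzwiller term is given explicitly, with an iteration whose
cost is linear in the number of reflections. We then prove that two orbits can
cancel to all orders. In every dimension from two on there are strictly convex
billiards whose wave trace is $C^\infty$ near the length of a periodic orbit,
and in the plane they are dense among all smooth strictly convex billiards.

\vspace{1cm}
\noindent PACS numbers: 03.65.Sq, 05.45.Mt

\newpage

\section{Introduction}

Trace formulas relate the spectrum of a billiard to its periodic orbits.
Balian and Bloch derived them from a multiple reflection expansion \cite{BB72},
and Gutzwiller expressed the amplitude of an isolated orbit by its stability
matrix \cite{Gut90}. The boundary integral equation leads to Gutzwiller's form
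directly. Harayama and Shudo showed this in two dimensions \cite{HS92}, and
Sieber in three, for isolated orbits and for families with axial symmetry
\cite{Sie98}. These derivations are formal and stop at the leading order.

Guillemin and Melrose proved the leading term for non-degenerate orbits in any
dimension, and showed that it is the beginning of a complete expansion
\cite{GM79,PS17}. Less is known about the values of the further terms. For
plane billiards the first correction was computed in \cite{GA93,VR96}, and
higher ones were studied in \cite{Zel04,Zel09,KKV24}. In higher dimensions
Hezari and Zelditch treated bouncing ball orbits \cite{HZ10}. The extension of
the corrections to three-dimensional billiards is listed as an open task in
\cite{Main04}, and we know of no formula for a general orbit.

The higher terms also decide whether an orbit is visible in the trace formula
at all. By the Poisson relation \cite{AM77,PS17}, the wave trace can be singular
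at $t>0$ only if $t$ is the length of a periodic ray. One may ask whether every
such length is singular. Koval and Vig constructed, for each finite $N$, domains
close to any ellipse whose wave trace is $C^N$ near the length of an orbit
\cite{KV24}. They expected that $C^\infty$ is possible and left this open.

The present paper has three results. Theorem~\ref{th1} turns the boundary
integral derivation of \cite{Sie98} into a proved formula that holds to all
orders, in every dimension, and without any assumption of non-degeneracy.
Theorem~\ref{th2} gives the first correction for an arbitrary non-degenerate
orbit and shows that all corrections are real multiples of powers of $1/ik$.
Theorem~\ref{th3} settles the question of \cite{KV24}: the Poisson relation can
be a strict inclusion in every dimension from two on, and in the plane this
happens for a dense set of strictly convex billiards.

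Several ingredients are taken from earlier work. The reduction to an operator
on a surface of section goes back to \cite{Bog92,SZ02,CP02}, and its
construction from layer potentials at a bouncing ball orbit to \cite{HZ10}.
Boundary values of the wave kernel are used in \cite{HZ12}. The role of the
highest derivative of the boundary was found in \cite{Zel09,HZ10}. The idea of
cancelling nearly degenerate orbits with opposite Maslov phases is that of
\cite{KV24}. There the number of orbits grows with $N$. The reality of the
corrections allows us to use two orbits for all orders.

\section{The boundary integral equation}
\label{secb}

Let $\D\subset\mathbb R^{m+1}$, $m\ge1$, be a bounded domain with $C^\infty$
boundary and outward normal $\hat n$. Its Dirichlet eigenvalues are $k_j^2$,
with real normalized eigenfunctions $\psi_j$. The expansion parameter is
\[
\vt=1/(ik)\,,\qquad k\to+\infty\,.
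\]
The boundary integral operator is
\begin{equation}
Qf(x')=-2\int_{\partial\D}\! d\sigma(x)\,\partial_{\hat n(x)}G_0(x',x)\,f(x)\,,
\quad
G_0=-\frac i4\Big(\frac{k}{2\pi l}\Big)^{\frac{m-1}2}H^{(1)}_{\frac{m-1}2}(kl)\,,
\end{equation}
where $l=|x'-x|$. For $m=2$ it is the transpose of the operator in \cite{Sie98}.
For $x'\ne x$ the expansion of the Hankel function gives the kernel
\begin{equation}\label{Q1}
Q_1(x',x)\sim-\cos\alpha\,\Big(\frac{k}{2\pi i l}\Big)^{m/2}e^{ikl}
\Big(1-\frac{m(m+2)}{8l}\,\vt+\dots\Big)\,,
\end{equation}
where $\cos\alpha=\hat n(x)\cdot(x-x')/l$. All coefficients of this series in
$\vt$ are real.

The formal starting point of \cite{Sie98} is the series
$\sum_n n^{-1}\Tr Q^n$. We avoid its divergences by selecting a window of
lengths. With the wave trace $w(t)=\sum_j\cos k_jt$ and a real function
$\chi\in C_0^\infty(0,\infty)$ we put
\begin{equation}
d_\chi(k)=\frac1\pi\int dt\,\chi(t)\,e^{ikt}\,w(t)\,.
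\end{equation}
Then $2\Re d_\chi(k)$ is the part of the level density that belongs to the
window.

A point of the boundary phase space is written $(x,\eta)$, where $\eta$ is the
tangential part of the unit direction, so that $|\eta|=\sin\alpha$. The billiard
map is $\beta$. Generalized rays are billiard trajectories which may also touch
the boundary or glide along it. We use two standard facts about the wave
equation.
\begin{itemize}
\item[(A)] Away from the singularities of its Dirichlet data, the singularities
of a solution meet the boundary only at $|\eta|\le1$ and propagate along
generalized rays. Limits of generalized rays are generalized rays
\cite{MS78}, \cite[chapter 24]{Hor85}.
\item[(B)] Near a point with $|\eta|<1$, a wave that only leaves the boundary,
or only arrives at it, is determined microlocally by its boundary values and is
given by geometrical optics. Its normal derivative is obtained from these values
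by a pseudodifferential operator. The passage to the next transversal reflection
is a Fourier integral operator associated with $\beta$ \cite{Tay75,GM79}.
\end{itemize}
All our operators commute with translations in time, and we write them as
functions of $k$ by means of $\int dt\,e^{ikt}$. Identities between them are
meant microlocally, near the rays considered, and modulo $O(k^{-\infty})$. They
may be differentiated in $k$.

We call a periodic ray an \emph{orbit} if it meets the boundary only
transversally. Repetitions are included. An interval $I=[a,b]$, $a>0$, is
\emph{admissible} if every periodic generalized ray with length in $I$ is an
orbit and has length in $(a,b)$. We then take $\chi\in C_0^\infty(a,b)$ equal to
one near all these lengths. Let $\Pi_n$ be the set of points $(x,\eta)$ on the
orbits with $n$ reflections and length in $I$. By (A), and because the flow is
smooth near an orbit, each $\Pi_n$ is compact and only finitely many are
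non-empty.

\section{The semiclassical reflection operator}
\label{secc}

Let $u_f$ be the wave that leaves the boundary into $\D$ with boundary values
$f$. We define $Tf$ as minus the values of $u_f$ at the next reflection. Thus
$Tf$ is the datum of the reflected wave. We will show that near a chord of an
orbit
\begin{equation}\label{T}
T=Q_1(1-Q_0)^{-1}\,,
\end{equation}
where $Q_0$ is the part of $Q$ near the diagonal, and that its kernel is
\begin{equation}\label{Tker}
T(x',x)\sim-\cos\alpha\,\Big(\frac{k}{2\pi i l}\Big)^{m/2}e^{ikl}
\sum_{j\ge0}b_j(x',x)\,\vt^j\,.
\end{equation}
The $b_j$ are real, $b_0=1$, and
\begin{equation}\label{b1}
b_1=\xi-\frac{m(m+2)}{8l}\,,\qquad
\xi=\frac1{2\cos\alpha}\Big(h+\frac{\II(\eta,\eta)}{\cos^2\alpha}\Big)\,.
\end{equation}
Here $\II$ is the second fundamental form at $x$, positive for a convex domain,
and $h$ is its trace. For $m=2$ the bracket in $\xi$ is
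$1/(R_a\cos^2\alpha)+1/R_b$, with the radii of curvature in the plane of
reflection and across it.

Let $s$ be the signed distance from the boundary, positive outside, and $y$ a
coordinate on the boundary. Then $\Delta=\partial_s^2+h\partial_s+\Delta_s$,
where $h$ and $\Delta_s$ now refer to the parallel surfaces. By (B), waves that
move towards increasing or decreasing $s$ satisfy $\partial_su=\Lambda_\pm u$.
With $\Lambda_\pm=ikP_\pm$ the Helmholtz equation becomes
\begin{equation}\label{ric}
\vt\,\partial_sP+P^2+\vt\,hP+\vt^2\Delta_s=1\,.
\end{equation}
We write $P_\pm\sim\sum_j\vt^jp_j^\pm(s,y,\vt\partial_y)$. Symbols are composed
by the rule
\[
p\circ p'\sim\sum_\nu\frac{\vt^{|\nu|}}{\nu!}\,\partial_\eta^\nu p\;\partial_y^\nu p'\,,
\]
which has real coefficients. So (\ref{ric}) determines real functions $p_j^\pm$
recursively, starting from $p_0^\pm=\pm p_0$ with $p_0=(1-|\eta|_s^2)^{1/2}$.
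The next order is
\[
p_1^\pm=-\frac{\partial_sp_0}{2p_0}-\frac h2
\mp\frac{\partial_\eta p_0\cdot\partial_yp_0+\delta}{2p_0}\,,
\]
where $\vt\delta$ is the subleading term in the symbol of $\vt^2\Delta_s$. At
$s=0$ we have $p_0=\cos\alpha$ and $\partial_s|\eta|_s^2=-2\,\II(\eta,\eta)$.
Hence $p_1^++p_1^-=-2\xi\cos\alpha$.

Now let $f$ be supported in a small piece of the boundary and microlocalized
near the initial point of the chord. Consider the retarded double layer
potential $v=2\int d\sigma\,\partial_{\hat n}G_0\,f$. Its singularities move away
from this piece on straight lines, along the chord on the inner side and along
its mirror image on the outer side. By the jump relations, $v$ has the inner
limit $(1-Q_0)f$, the outer limit $-(1+Q_0)f$, and a continuous normal
derivative. Therefore $\Lambda_-(1-Q_0)=-\Lambda_+(1+Q_0)$, that is
\begin{equation}\label{Q0}
Q_0=-(P_+-P_-)^{-1}(P_++P_-)\,.
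\end{equation}
This is a pseudodifferential operator with real symbol $\vt\xi+O(\vt^2)$.

Along the chord, $v$ is the wave $u_{(1-Q_0)f}$. The mirror ray does not pass
through the end point of the chord, and there $v=-Q_1f$. This proves (\ref{T}).
Only the chord enters, so that no ghost orbits arise even if $\D$ is not convex.
The kernel of $T$ is obtained by applying the transpose of $(1-Q_0)^{-1}$ to
(\ref{Q1}) in the variable $x$. Inversion, transposition and the action on
$e^{l/\vt}$ times a real series all preserve the reality of the coefficients.
This gives (\ref{Tker}) and (\ref{b1}), and a recursion for every $b_j$.

We shall need a bound on the derivatives that occur. Write the boundary as a
graph. At $s=0$ the function $p_j^\pm$ contains at most $j+1$ derivatives of the
graph function, and the factor $\cos\alpha$ in (\ref{Q1}) contains one. In the
operations just listed, each further power of $\vt$ adds at most two. Hence
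$b_j$ contains at most $2j+1$ derivatives.

The factor $(1-Q_0)^{-1}$ accounts for the terms of the multiple reflection
expansion in which consecutive points coincide. It is invisible at the leading
order, but not at the next. For example, on the unit sphere in $\mathbb R^3$ an
elementary integration gives $Q1=\vt+(1-\vt)e^{2ik}$. Thus $Q_0$ acts on
constants as $\vt$, in agreement with $\xi=1$. Then (\ref{T}) gives
$T=e^{2ik}$, which is the exact result for radial waves.

\section{Contributions of periodic orbits}
\label{secd}

\begin{theorem}\label{th1}
Let $I$ be admissible. Let $\omega_n$ be a smooth function on $(\partial\D)^n$
that equals one near the sequences of reflection points of the orbits in
$\Pi_n$, and is supported sufficiently close to them. Then
\begin{equation}\label{main}
d_\chi(k)=\frac1{2\pi i}\frac{d}{dk}\sum_nZ_n(k)+O(k^{-\infty})\,,
\end{equation}
where
\begin{equation}\label{Zn}
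Z_n=\frac1n\int d\sigma_1\dots d\sigma_n\;\omega_n\;
T(x_1,x_n)\dots T(x_3,x_2)\,T(x_2,x_1)\,.
\end{equation}
\end{theorem}

For the proof we first move the wave trace to the boundary. Consider the
solution of the wave equation in $\D$ that has given Dirichlet data and vanishes
in the past. Let $\Lambda$ map the data to its normal derivative. Expansion in
eigenfunctions and Green's formula show that for $t>0$ the kernel is
\[
\Lambda(t,x',x)=-\sum_j\frac{\sin k_jt}{k_j}\,
\partial_{\hat n}\psi_j(x')\,\partial_{\hat n}\psi_j(x)\,.
\]
With $V=x\cdot\hat n$, Rellich's identity \cite{Rel40} reads
$\int d\sigma\,V(\partial_{\hat n}\psi_j)^2=2k_j^2$. Hence
\begin{equation}\label{rel}
2w'(t)=\int d\sigma\,V(x)\,\Lambda(t,x,x)\,,\qquad t>0\,.
\end{equation}

By (A) and the closed graph theorem, the wave front set of the kernel for $t>0$
consists of pairs $(x,\eta)$, $(x',\eta')$ that are joined by a generalized ray
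of length $t$. It has no points of zero frequency, because these would be
elliptic in $x$ or in $x'$, and the kernel is symmetric. The restriction to
$x'=x$ is therefore well defined, and only points with $(x',\eta')=(x,\eta)$
produce singularities in (\ref{rel}). For $t\in I$ these are the points of the
sets $\Pi_n$. In particular, $w$ is smooth on the support of $\chi'$.

For data $f$ microlocalized near such a point, all reflections up to the time
$b$ are transversal, and the solution is $\sum_{n\ge0}u_{T^nf}$. At the $n$-th
reflection the arriving wave has the values $-T^nf$ and the departing wave has
the values $T^nf$. Together they have the normal derivative
$(\Lambda_--\Lambda_+)T^nf$.

Choose a pseudodifferential cutoff $\Theta_n$ that is the identity near $\Pi_n$.
We take its microsupport so small that it contains no other fixed point of
$\beta^n$, and that $\chi=1$ near the lengths of $n$ steps from its points. For an
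operator $F$ associated with $\beta^n$ we write $\tr F=\Tr(F\Theta_n)$. The
kernels of $\Lambda$ and of $\sum_n(\Lambda_--\Lambda_+)T^n\Theta_n$ agree
microlocally at all points with $t\in I$, $k>0$ and $(x',\eta')=(x,\eta)$. We
multiply (\ref{rel}) by $\chi e^{ikt}$ and integrate by parts. The result is
\begin{equation}\label{step1}
2\pi ik\,d_\chi(k)=\sum_n\tr\big[V(\Lambda_+-\Lambda_-)T^n\big]+O(k^{-\infty})\,.
\end{equation}
Modulo $O(k^{-\infty})$, $\tr$ does not depend on the cutoff and commutes with
$\partial_k$, since an operator whose canonical relation has no fixed point has
a negligible trace. It is also cyclic, because $\beta\,\Pi_n=\Pi_n$.

It remains to recognize the right-hand side of (\ref{step1}) as a derivative.
The generator of dilations $x\cdot\nabla-k\partial_k$ maps solutions of the
Helmholtz equation to solutions. In the time domain it is a differential
operator, so it creates no new singularities. On the boundary it equals
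$X+V\partial_{\hat n}-k\partial_k$, with a tangential vector field $X$. Applied
to $u_f$ it therefore gives the departing wave with the data
$(X+V\Lambda_--k\partial_k)f$. Evaluation at the next reflection yields
\[
(X+V\Lambda_+-k\partial_k)\,Tf=T\,(X+V\Lambda_--k\partial_k)f\,,
\]
or
\begin{equation}
k\,\frac{dT}{dk}=(X+V\Lambda_+)\,T-T\,(X+V\Lambda_-)\,.
\end{equation}
By cyclicity the terms with $X$ drop out of the trace, and
\[
\frac kn\,\frac{d}{dk}\tr T^n=\tr\big[V(\Lambda_+-\Lambda_-)T^n\big]\,.
\]
Finally, $\tr T^n$ and $nZ_n$ are integrals with the phase
$\cL=\sum_j|x_{j+1}-x_j|$. Their amplitudes agree near the stationary points,
which are the orbits. Thus they differ by $O(k^{-\infty})$, and
Theorem~\ref{th1} is proved. The structure of the stationary set was not used,
so the theorem includes families and orbits at a bifurcation.

\bigskip

We now evaluate (\ref{Zn}) for an orbit $\gamma$ with length $l_\gamma$,
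repetition number $r$ and reflection points $x_1,\dots,x_n$. The chord from
$x_j$ to $x_{j+1}$ has length $l_j$. Near $x_j$ the boundary is a graph over its
tangent plane,
\begin{equation}\label{graph}
X_j(y_j)=x_j+y_j-f_j(y_j)\,\hat n_j\,,
\end{equation}
so that $\hat n\,d\sigma=(\hat n_j+\nabla f_j)\,dy_j$. Up to a factor independent
of $y$, the leading amplitude in (\ref{Zn}) is $e^U$ with
\begin{equation}\label{U}
U=\sum_j\Big\{\log\big[(\hat n_j+\nabla f_j)\cdot(X_j-X_{j+1})\big]
-\frac{m+2}2\log|X_{j+1}-X_j|\Big\}\,.
\end{equation}
Let $\cL_a$ and $U_a$ be the Taylor terms of degree $a$ at $y=0$, and $\cH$ the
Hessian of $\cL$. It is related to the stability matrix $M$ by Hill's formula
\cite{BT10}
\begin{equation}\label{hill}
|\det\cH|=|\det(M-1)|\,\prod_j\frac{\cos^2\alpha_j}{l_j^m}\,.
\end{equation}
The orbit is non-degenerate if this does not vanish. We then put $W=-\cH^{-1}$,
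with $m\times m$ blocks $W_{ij}$. The average $\langle\,\cdot\,\rangle$ of a
polynomial is defined by Wick's rule with $\langle y_iy_j^T\rangle=W_{ij}$.

\begin{theorem}\label{th2}
A non-degenerate orbit contributes to $Z_n$ the term
\begin{equation}\label{Zg}
Z_\gamma\sim\frac{e^{ikl_\gamma-i\pi\mu/2}}{r\sqrt{|\det(M-1)|}}
\Big(1+\sum_{j\ge1}c_j\vt^j\Big)\,,\qquad\mu=2n+\ind\cH\,,
\end{equation}
where $\ind$ counts negative eigenvalues. All $c_j$ are real, and
\begin{equation}\label{c1}
c_1=\sum_{j=1}^n\Big(\xi_j-\frac{m(m+2)}{8l_j}\Big)
+\langle\cL_4+U_2\rangle+\frac12\big\langle(\cL_3+U_1)^2\big\rangle\,.
\end{equation}
For fixed $m$, $c_1$ can be computed with $O(n)$ arithmetic operations.
\end{theorem}

Indeed, the orbit gives $n/r$ stationary points with equal contributions. The
Gaussian integral at each of them is
$(2\pi i/k)^{nm/2}|\det\cH|^{-1/2}e^{-i\pi\ind\cH/2}$. With (\ref{Tker}) and
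(\ref{hill}) this gives the prefactor. The complete stationary phase expansion is
\begin{equation}\label{wick}
1+\sum_jc_j\vt^j=
e^{\frac\vt2\,\partial\cdot W\partial}
\Big[\exp\Big(\frac1\vt\sum_{a\ge3}\cL_a+\sum_{a\ge1}U_a\Big)
\prod_{i=1}^n\sum_{j\ge0}b_j(X_{i+1},X_i)\,\vt^j\Big]_{y=0}.
\end{equation}
Each factor $y$ counts as $\vt^{1/2}$, so every order contains finitely many
terms. They are all real, and those of order $\vt$ are listed in (\ref{c1}). The
polynomials are written out in appendix~\ref{apa}, and the iteration is derived
in appendix~\ref{apb}. This completes the proof.

The resulting contribution to the level density is
\begin{equation}
d_\gamma(k)=\frac{l_\gamma}{\pi r\sqrt{|\det(M-1)|}}
\Big[\cos\Big(kl_\gamma-\frac{\pi\mu}2\Big)
+\frac{c_1}k\sin\Big(kl_\gamma-\frac{\pi\mu}2\Big)+O(k^{-2})\Big].
\end{equation}
For $m=2$ the first term is the result of \cite{Sie98}. The rule for $\mu$ given
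there counts the negative eigenvalues of $\cH$ by eliminating one reflection
point at a time.

Families in an axially symmetric billiard with $m=2$ are treated in the same
way. Let $x_1$ have the distance $\rho>0$ from the axis, and let $N$ rotations
map the orbit to itself. We integrate over the azimuth of $x_1$ exactly. This
restricts $y_1$ to the tangent of the meridian and multiplies the measure by
$2\pi\rho(y_1)$. The family gives $n/(rN)$ circles of stationary points. If the
restricted Hessian $\cH'$ is non-singular, then
\begin{equation}
Z_\gamma\sim\frac{2\pi\rho}{rN}\Big(\frac k{2\pi i}\Big)^{1/2}
\frac{e^{ikl_\gamma-i\pi(2n+\ind\cH')/2}}{\sqrt{|\det\cH'|}}
\prod_j\frac{\cos\alpha_j}{l_j}\;\Big(1+\sum_jc_j\vt^j\Big)\,.
\end{equation}
Equations (\ref{c1}) and (\ref{wick}) remain valid with $W=-\cH'^{-1}$ and with
$U+\log\rho(y_1)$ in place of $U$.

For the next section we record how the $c_j$ of a non-degenerate orbit can be
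changed.

\begin{lemma}\label{lem}
The coefficient $c_j$ depends only on derivatives of the boundary up to the order
$2j+2$. Suppose that $x_1$ is visited once per primitive period, and displace the
boundary near $x_1$ outwards by $\tau(v\cdot y)^{2j+2}$, where $j\ge1$ and $v$ is
a tangent vector. Then the prefactor in (\ref{Zg}) and $c_1,\dots,c_{j-1}$ are
unchanged, and $c_j$ increases by
\begin{equation}\label{top}
2r\cos\alpha_1\,(2j+1)!!\;(v\cdot W_{11}v)^{j+1}\,\tau\,.
\end{equation}
\end{lemma}

To see this, count orders in (\ref{wick}). The term $\cL_a$ has order
$\vt^{a/2-1}$ and contains at most $a$ derivatives of the boundary. The term
$U_a$ has order $\vt^{a/2}$ and contains at most $a+1$. The Taylor term of degree
$a$ of $b_i$ has order $\vt^{i+a/2}$ and contains at most $2i+a+1$. So $c_j$
contains no derivative of order above $2j+2$, and those of order $2j+2$ occur
only in $\langle\cL_{2j+2}\rangle$. Each of the $r$ visits to $x_1$ adds
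$2\cos\alpha_1\,\tau(v\cdot y)^{2j+2}$ to $\cL_{2j+2}$. By cyclic symmetry all
visits have the same diagonal block $W_{11}$, and Wick's rule gives (\ref{top}).

\section{Complete cancellation of periodic orbits}
\label{sece}

Strictly convex means here that the boundary is $C^\infty$ with positive
principal curvatures. We call the length $L$ of an orbit \emph{silent} if $w(t)$
is $C^\infty$ in a neighbourhood of $L$.

\begin{theorem}\label{th3}
\textup{(a)} The strictly convex plane domains that have a silent length are
dense, in the $C^\infty$ topology, among all strictly convex plane domains.

\textup{(b)} In every dimension $m+1\ge3$ there are strictly convex domains,
arbitrarily close to the unit ball in the $C^\infty$ topology, for which $L=4$ is
a silent length.

In both cases $L$ is isolated in the length spectrum. Up to time reversal it is
the length of exactly two orbits, and both are non-degenerate.
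\end{theorem}

Part (b) has no analogue near the disc, where the lengths of the two-bounce
orbits are always singular \cite{HZ22}.

For two non-degenerate orbits $\gamma_1,\gamma_2$ of length $L$ we add to each
$Z_{\gamma_i}$ the term of the reversed orbit, if that is a different one. The
reversed orbit has the same phase function and the same prefactor. The sum thus
has the form
\[
a_i\,e^{ikL-i\pi\mu_i/2}\Big(1+\sum_jc_{i,j}\vt^j\Big)\,,\qquad a_i>0\,,
\]
where the $c_{i,j}$ are real and obey Lemma~\ref{lem}. We will arrange that
\begin{equation}\label{goal}
\mu_2-\mu_1\equiv2\pmod 4\,,\qquad a_1=a_2\,,\qquad
c_{1,j}=c_{2,j}\quad(j\ge1)\,,
\end{equation}
and that no other periodic ray has length $L$. Fix an integer $J\ge1$. Every
perturbation below can be made arbitrarily small in $C^{2J+3}$. As $J$ is
arbitrary, this gives approximation in $C^\infty$.

\paragraph{Two degenerate orbits.}
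We start from two orbits $\gamma_i$ of the same length $L$. They are $r_i$-fold
repetitions of polygons whose vertices are all distinct, and they have $n_i$
reflections. For each of them we require the following. The Hessian of $\cL$ in
$z=(y_2,\dots,y_{n_i})$ is non-singular, with index $\iota_i$, and for every
$y_1$ near $0$ the stationary point in $z$ is again an $r_i$-fold repeated orbit
of length $L$. We also need integers $0\le\sigma_i\le m$ with
\begin{equation}\label{cong}
(2n_2+\iota_2+\sigma_2)-(2n_1+\iota_1+\sigma_1)\equiv2\pmod4\,.
\end{equation}

In case (b) we take two diameters of the ball. Then $L=4$, $n_i=2$ and
$\iota_i=m$, and we choose $\sigma_1=0$, $\sigma_2=2$.

In case (a) we first approximate the given boundary by an analytic one. Kaloshin
and Zhang \cite[Theorem 1.1(1) and section 6]{KZ18} proved that for all large $q$
there is an analytic boundary with a caustic of rotation number $1/q$, and that
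these boundaries converge to the given analytic one in an analytic norm. They
have a regular parametrization $x(\theta)$, $\theta\in\mathbb R/\mathbb Z$, in
which the points $x(\theta+j/q)$ form an orbit for every $\theta$. All these
orbits have the same length $l_0$. We fix a large odd $q$ and two of the polygons
with disjoint vertices.

Near the vertices of the first polygon we replace the boundary by its image
under a dilation with the factor $(r+1)/r$, and interpolate with a fixed cutoff.
For large $r$ this change is small in $C^\infty$. Let $\gamma_1$ be the $r$-fold
repetition of the dilated polygon and $\gamma_2$ the $(r+1)$-fold repetition of
the other. Both have length $L=(r+1)l_0$ and lie in local families.

In the parameter $\theta$ the Hessian of each is cyclic tridiagonal. Its
off-diagonal elements $B_j$ are positive multiples of
$\cos\alpha_j\cos\alpha_{j+1}/l_j$, and $(1,\dots,1)$ is a null vector. Its
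quadratic form is therefore $-\sum_jB_j(\theta_j-\theta_{j+1})^2$, which is
negative definite on $\theta_1=0$. So $\iota_i=n_i-1$, and the left-hand side of
(\ref{cong}) is $3q+\sigma_2-\sigma_1$. We take $(\sigma_1,\sigma_2)=(1,0)$ if
$q\equiv1\pmod4$, and $(0,1)$ if $q\equiv3\pmod 4$.

\paragraph{The orders up to $J$.}
Near the first vertex of $\gamma_i$ we displace the boundary outwards by
$\eps\phi_i(y)$, where
\begin{equation}
\phi_1=\zeta(y)\;y\cdot S_1y\,,\qquad
\phi_2=\zeta(y)\Big(\lambda\,y\cdot S_2y+\sum_{j=1}^J\tau_j(v\cdot y)^{2j+2}\Big)\,.
\end{equation}
Here $S_i$ is diagonal with elements $\pm1$, of which $\sigma_i$ are negative,
$v$ is the first basis vector, and $\lambda>0$. The cutoff $\zeta$ equals one
near $0$ and vanishes near the other vertices. Both orbits persist with the same
length.

The stationary value of $\cL$ with respect to $z$ is constant for $\eps=0$. It
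therefore has the form $L+\eps\Psi_i(y_1;\eps)$, where $\Psi_i$ is smooth in all
variables and parameters, including at $\eps=0$. First order variation of the
length gives
\[
\Psi_i''(0;0)=2r_i\cos\alpha_1\,\phi_i''(0)\,.
\]
For small $\eps>0$ the orbits are thus non-degenerate, with
$\mu_i=2n_i+\iota_i+\sigma_i$ and $W_{11}=-[\eps\Psi_i''(0;\eps)]^{-1}$. By
(\ref{cong}), the first condition in (\ref{goal}) holds.

We compute the coefficients by integrating over $z$ first. This gives a series in
$\vt$ whose coefficients are smooth at $\eps=0$. The remaining integral over
$y_1$ has the phase $k\eps\Psi_i$, and gives a factor $\eps^{-m/2}$ times a
series in $\vt/\eps$ with smooth coefficients. Hence $\eps^{m/2}a_i$ and
$\eps^jc_{i,j}$ extend smoothly to $\eps=0$.

At $\eps=0$ the ratio $a_2/a_1$ is a positive constant times $\lambda^{-m/2}$,
and it never depends on the $\tau_j$. The implicit function theorem gives
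$\lambda(\eps)$, with a positive limit, such that $a_1=a_2$. By Lemma~\ref{lem},
$\eps^jc_{2,j}$ does not depend on $\tau_{j+1},\dots,\tau_J$ and is affine in
$\tau_j$, with the slope
\[
2r_2\cos\alpha_1\,(2j+1)!!\,(\eps\,v\cdot W_{11}v)^{j+1}\,.
\]
This has a finite non-zero limit. So the equations $c_{1,j}=c_{2,j}$, $j\le J$,
can be solved one after another, and the $\tau_j(\eps)$ stay bounded as
$\eps\to0$. The displacements $\eps\phi_i$ then tend to zero in $C^\infty$. We
now fix a small $\eps$. The $J+1$ equations just solved have a triangular,
non-singular Jacobian with respect to $(\lambda,\tau_1,\dots,\tau_J)$.

\paragraph{Other orbits on the same vertices.}
Let $\cV$ be the set of vertices of the two polygons. An orbit that uses a side
of one of the polygons is a repetition of that polygon or of its reverse. Any
other orbit with all vertices in $\cV$ requires points $x_a,x_b,x_c\in\cV$ such
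that $x_bx_ax_c$ obeys the law of reflection at $x_a$, where $x_b$ and $x_c$ are
not neighbours of $x_a$ in its polygon. The case $x_b=x_c$ is allowed.

Suppose that such a relation holds. Move the neighbour $x_{a+1}$ slightly on the
ellipsoid with foci $x_a$ and $x_{a+2}$, which is a sphere in case (b). Define
the normals at all vertices as the bisectors of the new polygons. The lengths
are preserved. The points $x_a,x_b,x_c$ stay fixed, but the normal at $x_a$
changes, so the relation is destroyed. Relations that already fail continue to
fail after a sufficiently small move. Finitely many arbitrarily small moves
therefore destroy them all.

We carry the boundary near each vertex along by a rigid motion close to the
identity, and interpolate with fixed cutoffs. Since the Jacobian above is
non-singular, a small change of $(\lambda,\tau_1,\dots,\tau_J)$ restores the
$J+1$ equations. This affects neither the vertices nor their normals. We still
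have $v\cdot W_{11}v\ne0$ for $\gamma_2$.

\paragraph{The orders above $J$.}
For $j=J+1,J+2,\dots$ we add the displacement
$\tau_j(v\cdot y)^{2j+2}\zeta(y/\delta_j)$ at the first vertex of $\gamma_2$. By
Lemma~\ref{lem} there is a real $\tau_j$ which gives $c_{2,j}=c_{1,j}$ and
preserves the earlier equations. This number does not depend on $\delta_j$, while
the $C^{2j+1}$ norm of the displacement is $O(\delta_j)$. As in Borel's lemma, we
choose $\delta_j$ so that this norm is less than $2^{-j}\delta$, where $\delta>0$
is arbitrary. The sum converges in $C^\infty$ and is smaller than $\delta$ in
$C^{2J+3}$. Now (\ref{goal}) holds in full.

\paragraph{The remaining rays of length $L$.}
Let $g\ge0$ be a smooth function on the boundary that vanishes exactly on $\cV$,
and there to infinite order. The displacement $x\mapsto x+s\,g(x)\hat n(x)$
preserves all derivatives of the boundary at $\cV$, and hence (\ref{goal}).

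For each $n$ regard $\cL$ as a function of $s$ and of $n$ boundary points,
consecutive ones being distinct. At an orbit, $\partial_s\cL$ is the sum over the
reflections of $2\cos\alpha_j$ times the normal velocity of the boundary. For
small $s$ it is positive unless all vertices lie in $\cV$. In the open set
$\partial_s\cL>0$ the equation $\cL=L$ defines a smooth hypersurface. The
critical points of the function $s$ on this hypersurface are exactly the orbits
of length $L$ in the open set. By Sard's theorem, applied for all $n$, there are
no such orbits for almost every small $s$. Then $\gamma_1$, $\gamma_2$ and their
reverses are the only orbits of length $L$.

In a strictly convex domain the only other periodic generalized rays are the
closed geodesics of the boundary. In case (a) the perimeter increases strictly
with $s$, so $L$ is a multiple of it for at most finitely many small $s$. We avoid
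these values. In case (b) the principal curvatures are less than $3/2$. By
Fenchel's theorem a closed geodesic is then longer than $4\pi/3>4$.

If other periodic rays had lengths tending to $L$, then by (A) a subsequence
would converge to one of the $\gamma_i$ or its reverse. This contradicts their
non-degeneracy. So $L$ is isolated, and a small interval around it is
admissible. Theorems~\ref{th1} and~\ref{th2}, together with (\ref{goal}), give
$d_\chi(k)=O(k^{-\infty})$ for $k\to+\infty$. The same holds for $k\to-\infty$ by
complex conjugation. Therefore $\chi w$ is smooth, and Theorem~\ref{th3} is
proved.

The construction silences one length, and says nothing about its multiples. We
do not know whether the density statement (a) holds in higher dimensions.

\appendix

\section{The polynomials in the first correction}
\label{apa}

Both $\cL$ and $U$ are sums over chords. Consider a chord with length $l$ and
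unit direction $e$. Unprimed quantities refer to its initial point and primed
ones to its end point. In this appendix $f_a$ is the Taylor term of degree $a$ of
the graph function in (\ref{graph}). The displaced chord is
$le+\delta_1+\delta_2+\dots$, with
\[
\delta_1=y'-y\,,\qquad\delta_a=f_a(y)\,\hat n-f_a'(y')\,\hat n'\quad(a\ge2)\,.
\]
Put $u_a=e\cdot\delta_a$ and $v_a=\delta_a-u_ae$. Expanding
$[(l+u)^2+|v|^2]^{1/2}$, we find that the chord contributes $\ell_a$ to $\cL_a$,
where
\begin{align}
\ell_2&=u_2+\frac{|v_1|^2}{2l}\,,\qquad
\ell_3=u_3+\frac{v_1\cdot v_2}l-\frac{u_1|v_1|^2}{2l^2}\,,\notag\\
\ell_4&=u_4+\frac{|v_2|^2+2v_1\cdot v_3}{2l}
-\frac{u_2|v_1|^2+2u_1\,v_1\cdot v_2}{2l^2}
+\frac{4u_1^2|v_1|^2-|v_1|^4}{8l^3}\,.
\end{align}
The argument of the first logarithm in (\ref{U}) is
$l\cos\alpha\,(1+\nu_1+\nu_2+\dots)$, with
\begin{equation}
\nu_1=-\frac{\hat n\cdot\delta_1+l\,e\cdot\nabla f_2}{l\cos\alpha}\,,\qquad
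\nu_2=-\frac{\hat n\cdot\delta_2+\delta_1\cdot\nabla f_2+l\,e\cdot\nabla f_3}{l\cos\alpha}\,.
\end{equation}
The contributions of the chord to $U_1$ and $U_2$ are therefore
\begin{equation}
\nu_1-\frac{m+2}2\,\frac{u_1}l\qquad\text{and}\qquad
\nu_2-\frac{\nu_1^2}2-\frac{m+2}2\Big(\frac{\ell_2}l-\frac{u_1^2}{2l^2}\Big)\,.
\end{equation}

As an example, take the orbit with two reflections between equal mirrors
$f=\kappa|y|^2/2+\kappa_4|y|^4$ at the distance $l$. The variables
$(y_1\pm y_2)/\sqrt2$ have the covariances $W_+=1/(2\kappa)$ and
$W_-=1/(2\kappa-4/l)$, and $\cL_3=U_1=0$. Equation (\ref{c1}) becomes
\begin{align}
c_1={}&m\kappa\Big(1-\frac{W_+-W_-}l+\frac{mW_+W_-}{l^2}\Big)\notag\\
&+m(m+2)\Big(\frac1{4l}-\kappa_4(W_++W_-)^2+\frac{(\kappa l-1)W_-^2}{l^3}\Big)\,.
\end{align}
For two spherical obstacles of radius one we have $\kappa=-1$ and
$\kappa_4=-1/8$. As $l\to\infty$, $c_1$ tends to $-5/8$ for $m=1$ and to $-1$ for
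$m=2$. The factor per reflection is then $1+5i/(16k)$ and $1+i/(2k)$,
respectively. These are the classical corrections for backscattering from a soft
cylinder and a soft sphere \cite{BSU69}.

\section{Determination of the first correction by iteration}
\label{apb}

Write $\cL_2=\sum_j(\frac12y_j\cdot A_jy_j+y_j\cdot B_jy_{j+1})$, with indices
modulo $n$ and with $B_j$ coming from the $j$-th chord. Transversality makes
$B_j$ invertible. For $z_j=(y_j,y_{j+1})$ the linearized motion is
$z_j=M_jz_{j-1}$, where
\begin{equation}
M_j=\begin{pmatrix}0&1\\-B_j^{-1}B_{j-1}^T&-B_j^{-1}A_j\end{pmatrix}.
\end{equation}
The products $M^{(j)}=M_jM_{j-1}\dots M_{j-n+1}$ are conjugate to the stability
matrix. They follow from each other by $M^{(j)}=M_jM^{(j-1)}M_j^{-1}$.

The equation $\cH W=-1$ says that $W_{ij}$, as a function of $i$, is a periodic
solution of the linearized motion with a source at $i=j$. Hence
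\begin{equation}
\Gamma_j:=\begin{pmatrix}W_{jj}\\W_{j+1,j}\end{pmatrix}
=(1-M^{(j)})^{-1}\begin{pmatrix}0\\-B_j^{-1}\end{pmatrix},
\end{equation}
and $\langle z_iy_j^T\rangle=M_i\dots M_{j+1}\Gamma_j$ for $j<i<j+n$. In
particular,
\[
C_j:=\langle z_jz_j^T\rangle=
\begin{pmatrix}W_{jj}&W_{j+1,j}^T\\W_{j+1,j}&W_{j+1,j+1}\end{pmatrix},\qquad
C_j':=\langle z_jz_{j-1}^T\rangle=(M_j\Gamma_{j-1},\;\Gamma_j)\,.
\]
For $1\le j<i\le n$ it follows that
\begin{equation}\label{Cij}
C_{ij}:=\langle z_iz_j^T\rangle=M_i\dots M_{j+2}\,C'_{j+1}\,,
\end{equation}
where the product of the $M$'s is empty for $i=j+1$.

The $j$-th chord contributes a polynomial in $z_j$ to $\cL_4+U_2$, and its
average requires only $C_j$. It also contributes a polynomial $F_j(z_j)$ to
$\cL_3+U_1$. Let $F_j^{(3)}$ be the symmetric tensor of the cubic part of $F_j$.
Let $F_j^{(1)}$ be the vector of the linear part plus three times the contraction
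of $F_j^{(3)}$ with $C_j$. Wick's rule gives
\[
\langle F_iF_j\rangle=\sum_{a=1,3}a!\;F_i^{(a)}\cdot C_{ij}^{\otimes a}F_j^{(a)}\,.
\]
By (\ref{Cij}) the sum over $j<i$ can be accumulated along the orbit. Start with
$w_1^{(a)}=0$ and put
\begin{equation}
w_j^{(a)}=M_j^{\otimes a}\,w_{j-1}^{(a)}+(C_j')^{\otimes a}F_{j-1}^{(a)}\,,
\qquad j=2,\dots,n\,.
\end{equation}
Then
\begin{equation}
\frac12\big\langle(\cL_3+U_1)^2\big\rangle=\sum_{j=1}^n\sum_{a=1,3}a!\;
F_j^{(a)}\cdot\Big(w_j^{(a)}+\frac12C_j^{\otimes a}F_j^{(a)}\Big)\,.
\end{equation}
Thus $c_1$ is obtained in a fixed number of traversals of the orbit. Only
matrices of size $2m$ and tensors of rank at most four occur, whatever the number
of reflections.

\begin{thebibliography}{99}
\bibitem{BB72} R.~Balian and C.~Bloch, Ann. Phys. {\bf 69} (1972) 76.
\bibitem{Gut90} M.~C.~Gutzwiller, {\it Chaos in Classical and Quantum Mechanics},
Springer, 1990.
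\bibitem{HS92} T.~Harayama and A.~Shudo, Phys. Lett. A {\bf 165} (1992) 417.
\bibitem{Sie98} M.~Sieber, Billiard systems in three dimensions: the boundary
integral equation and the trace formula, Nonlinearity {\bf 11} (1998) 1607.
\bibitem{GM79} V.~Guillemin and R.~Melrose, Adv. Math. {\bf 32} (1979) 204.
\bibitem{PS17} V.~Petkov and L.~Stoyanov, {\it Geometry of the Generalized
Geodesic Flow and Inverse Spectral Problems}, 2nd ed., Wiley, 2017.
\bibitem{GA93} P.~Gaspard and D.~Alonso, Phys. Rev. A {\bf 47} (1993) R3468.
\bibitem{VR96} G.~Vattay and P.~E.~Rosenqvist, Phys. Rev. Lett. {\bf 76} (1996) 335.
\bibitem{Zel04} S.~Zelditch, Commun. Math. Phys. {\bf 248} (2004) 357.
\bibitem{Zel09} S.~Zelditch, Ann. of Math. {\bf 170} (2009) 205.
\bibitem{KKV24} V.~Kaloshin, I.~Koval and A.~Vig, Balian--Bloch wave invariants
for nearly degenerate orbits, arXiv:2404.02381.
\bibitem{HZ10} H.~Hezari and S.~Zelditch, Geom. Funct. Anal. {\bf 20} (2010) 160,
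arXiv:0902.1373.
\bibitem{Main04} J.~Main et al., Classical, semiclassical, and quantum
investigations of the 4-sphere scattering system, arXiv:nlin/0311021.
\bibitem{AM77} K.~G.~Andersson and R.~B.~Melrose, Invent. Math. {\bf 41} (1977) 197.
\bibitem{KV24} I.~Koval and A.~Vig, Silent orbits and cancellations in the wave
trace, Anal. PDE, to appear, arXiv:2408.09238.
\bibitem{Bog92} E.~B.~Bogomolny, Nonlinearity {\bf 5} (1992) 805.
\bibitem{SZ02} J.~Sj\"ostrand and M.~Zworski, J. Math. Pures Appl. {\bf 81} (2002) 1.
\bibitem{CP02} F.~Cardoso and G.~Popov, Asymptot. Anal. {\bf 30} (2002) 217.
\bibitem{HZ12} H.~Hezari and S.~Zelditch, Anal. PDE {\bf 5} (2012) 1105.
\bibitem{MS78} R.~B.~Melrose and J.~Sj\"ostrand, Commun. Pure Appl. Math.
{\bf 31} (1978) 593 and {\bf 35} (1982) 129.
\bibitem{Hor85} L.~H\"ormander, {\it The Analysis of Linear Partial Differential
Operators III}, Springer, 1985.
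\bibitem{Tay75} M.~E.~Taylor, Commun. Pure Appl. Math. {\bf 28} (1975) 457.
\bibitem{Rel40} F.~Rellich, Math. Z. {\bf 46} (1940) 635.
\bibitem{BT10} S.~V.~Bolotin and D.~V.~Treschev, Russ. Math. Surv. {\bf 65} (2010) 191.
\bibitem{HZ22} H.~Hezari and S.~Zelditch, Ann. of Math. {\bf 196} (2022) 1083.
\bibitem{KZ18} V.~Kaloshin and K.~Zhang, Density of convex billiards with rational
caustics, Nonlinearity {\bf 31} (2018) 5214, arXiv:1706.07968.
\bibitem{BSU69} J.~J.~Bowman, T.~B.~A.~Senior and P.~L.~E.~Uslenghi (eds.),
{\it Electromagnetic and Acoustic Scattering by Simple Shapes}, North-Holland, 1969.
\end{thebibliography}

\end{document}
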